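\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{theoremalpha}{Theorem}
\renewcommand{\thetheoremalpha}{\Alph{theoremalpha}}
\newtheorem{corollaryalpha}[theoremalpha]{Corollary}
\newtheorem{propositionalpha}[theoremalpha]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\lra}{\longrightarrow}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\prim}{\mathrm{prim}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Hlim}{H^n_{\mathrm{lim}}}

\begin{document}

\title{Hodge numbers of smooth varieties of given degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

This paper proves that among smooth complex projective varieties of a given degree, hypersurfaces have the largest Hodge numbers.

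Let us first recall what those numbers are. Fix $d\ge 1$, and for $p,q\ge 0$ put
\[
M(p,q)\ =\ \#\Big\{\, a\in \ZZ^{p+q+2}\ \Big|\ 0<a_i<d,\ \ \textstyle\sum a_i=(q+1)d\,\Big\}.
\]
We set $M(p,q)=0$ if $p$ or $q$ is negative. The integer $M(p,q)$ is the dimension of a graded piece of the Jacobian ring of a non-singular form of degree $d$. By a theorem of Griffiths \cite{Griffiths}, a smooth hypersurface $Y$ of degree $d$ and dimension $p+q$ has
\begin{equation}\label{Griffiths.Eqn}
h^{p,q}(Y)\ =\ M(p,q)+\delta_{pq},
\end{equation}
where $\delta_{pq}$ is the Kronecker symbol. For instance $M(k,0)=\binom{d-1}{k+1}$.

Now let $X\subseteq\PP^r$ be a smooth irreducible variety of dimension $n$ and degree $d$, in any codimension. The problem of bounding its Hodge numbers in terms of $d$ goes back to Castelnuovo, who treated curves. Harris \cite{Harris} extended Castelnuovo's theorem to the geometric genus. If $X$ is non-degenerate of codimension $e\ge1$, and $d-1=m_1+\ldots+m_e$ with the positive integers $m_i$ as nearly equal as possible, then
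\begin{equation}\label{Harris.Eqn}
h^{n,0}(X)\ \le\ \binom{m_1}{n+1}+\ldots+\binom{m_e}{n+1}.
\end{equation}
In particular $h^{n,0}$ is largest for hypersurfaces.

For the other Hodge numbers, the known results are less precise or else restrict the degree. The bounds of Milnor \cite{Milnor} and Thom \cite{Thom} on Betti numbers involve the ambient dimension. Laszlo and Viterbo \cite{LV} gave a bound of the shape $C(n)\,d^{n+1}$. The closest work is that of Zak \cite{Zak1}, \cite{Zak2}, who developed a Castelnuovo theory for Betti numbers, and identified the varieties that maximize the middle Hodge numbers when $d$ is sufficiently large. At the other extreme, the varieties with $d<n$ are described by a conjecture of Barth and Ionescu, recently proved by Fedorov \cite{Fedorov}. Between these ranges there is no classification. As far as we are aware, the question whether some variety of higher codimension can exceed \eqref{Griffiths.Eqn} has remained open there.

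The difficulty is already visible on surfaces. One would like to project $X$ onto a hypersurface $Z\subseteq\PP^{n+1}$ and then smooth $Z$. This works for holomorphic forms, which are birational invariants, but other classes can be lost. Take a quartic del Pezzo surface $X\subseteq \PP^4$ and two incident lines $L,L'\subseteq X$, and project from a general point of the plane that they span. The two lines have the same image, so any class pulled back from $Z$ has the same degree on both. Hence the primitive class $[L]-[L']$ does not come from $Z$.

Our main theorem answers the question in every dimension and degree.

\begin{theoremalpha}\label{Main.Thm}
Let $X\subseteq \PP^r$ be a smooth irreducible complex projective variety of dimension $n$ and degree $d$. Then
\[
h^{p,q}(X)\ \le\ M(p,q)+\delta_{pq}\qquad\text{whenever } p+q\le n.
\]
If $X$ has codimension at least two in its linear span, and $d\ge |p-q|+2$, then the inequality is strict.
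\end{theoremalpha}

\noindent (The numbers with $p+q>n$ are determined by Serre duality.) In view of \eqref{Griffiths.Eqn}, the bound is attained for every $d$, $p$ and $q$ with $p+q\ge1$. When $d\ge n+2$, equality for a single pair $(p,q)$ forces $X$ to be a hypersurface in its span.

Summing over $p+q=i$, and noting when $M(p,q)$ vanishes, one obtains:

\begin{corollaryalpha}\label{Betti.Cor}
In the situation of Theorem \ref{Main.Thm},
\[
b_i(X)\ \le\ \frac{(d-1)^{i+2}+(-1)^i(d-1)}{d}+\frac{1+(-1)^i}{2}\qquad\text{for } i\le n.
\]
Moreover $h^{p,q}(X)=0$ if $q<p$, $p+q\le n$ and $(q+1)d<p+q+2$.
\end{corollaryalpha}

Theorem \ref{Main.Thm} comes from a stronger estimate for primitive cohomology. Write $h$ for the hyperplane class, and for $i\le n$ let $H^i_\prim(X)\subseteq H^i(X)$ be the kernel of multiplication by $h^{n-i+1}$.

\begin{theoremalpha}\label{Prim.Thm}
Assume in addition that $X$ has dimension $n\ge2$, and codimension at least two in its linear span. Then for $p+q=n$,
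\[
h^{p,q}_\prim(X)\ \le\ M(p,q)-M(p-1,q-1).
\]
\end{theoremalpha}

\noindent This estimate is not sharp in general, and we do not determine the maximum of $h^{p,q}$ in a fixed codimension $e\ge 2$. What matters here is that the right-hand sides telescope along the Lefschetz decomposition.

The proof has two steps. The first shows that the loss seen on the del Pezzo surface does not occur when the center of projection is general.

\begin{propositionalpha}\label{Descent.Prop}
Assume that $r\ge n+2$, and let $\pi:X\lra Z\subseteq\PP^{n+1}$ be a general linear projection. Then
\[
H^n_\prim(X,\QQ)\ \subseteq\ \pi^*H^n(Z,\QQ).
\]
\end{propositionalpha}

\noindent The equations $\pi(x)=\pi(x')$ vanish in excess along the diagonal of $X\times X$. After blowing up the diagonal, we realize the residual locus as a general linear section of a $\PP^1$-bundle. The theorem of the fixed part then reduces the Proposition to a short computation with Chern classes.

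It follows that $H^n_\prim(X)$ survives in the limit mixed Hodge structure of every deformation of $Z$ as a hypersurface. In the second step we choose the deformation so that its general member keeps one singular point, of type $uv+w_1^d+\ldots+w_{n-1}^d$. This is possible because $Z$ is singular in codimension one. The spectrum of that point accounts for the term $M(p-1,q-1)$. Comparing spectra with the Hodge numbers of a smooth hypersurface is an idea familiar from Varchenko's bound on the number of singular points \cite{Varchenko2}.

Proposition \ref{Descent.Prop} is proved in \S1. In \S2 we assemble what is needed about degenerations of hypersurfaces, and the two theorems are deduced in \S3. All varieties are complex, and cohomology has rational coefficients except where a Hodge filtration is involved.

\numberwithin{equation}{section}

\section{General projections and primitive cohomology}

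Our goal in this section is Proposition \ref{Descent.Prop}. We use three theorems of Deligne.

\begin{enumerate}
\item[(D1)] Let $\mathcal T\lra G$ be a surjective morphism of smooth irreducible projective varieties, smooth over a dense open set $G^0\subseteq G$, and let $T$ be a fibre over $G^0$. Then the image of $H^*(\mathcal T)\lra H^*(T)$ is the space of invariants of $\pi_1(G^0)$ \cite[4.1.1]{HodgeII}.
\item[(D2)] In the same situation, the representation of $\pi_1(G^0)$ on $H^*(T)$ is semisimple \cite[4.2.6]{HodgeII}.
\item[(D3)] Let $X\lra Z$ and $(p_1,p_2):X'\lra X\times_ZX$ be surjective morphisms of projective schemes, with $X$ and $X'$ smooth but possibly disconnected. Then the sequence
\[
H^n(Z)\lra H^n(X)\xrightarrow{\ p_1^*-p_2^*\ }H^n(X')
\]
is exact \cite[8.2.5]{HodgeIII}. This expresses the degeneration at $E_2$ of the weight spectral sequence of a smooth hypercovering of $Z$.
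\end{enumerate}

The following consequence of (D1) and (D2) is of a standard kind. Closely related statements appear in the work of de Cataldo and Migliorini \cite{dCM}.

\begin{lemma}\label{Restriction.Lemma}
Let $\sigma:S\lra\PP^r$ be a morphism from a smooth irreducible projective variety, and let $\zeta$ be the pull-back of the hyperplane class. Let $T=\sigma^{-1}(\Lambda)$, where $\Lambda\subseteq\PP^r$ is a general linear space of codimension $c$. If $\beta\in H^*(S)$ satisfies $\beta\,\zeta^c=0$, then $\beta|_T=0$.
\end{lemma}

\begin{proof}
Let $G$ be the product of $c$ copies of the dual projective space, and put
\[
\mathcal T\ =\ \big\{(s,H_1,\ldots,H_c)\in S\times G\ \big|\ \sigma(s)\in H_i\text{ for all } i\big\}.
\]
Then $T$ is a general fibre of $\mathcal T\lra G$. We may assume that this map is surjective, since otherwise $T$ is empty. The variety $\mathcal T$ is a fibre product of projective bundles over $S$. So it is smooth, and by Leray--Hirsch its cohomology ring is generated by classes pulled back from $S$ and from $G$. By (D1), the image $I$ of $H^*(S)\lra H^*(T)$ is therefore the space of monodromy invariants.

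By (D2) we can write $H^*(T)=I\oplus I'$, where $I'$ is a sum of non-trivial irreducible representations. The Poincar\'e pairing on $T$ is monodromy invariant, so $I$ and $I'$ are orthogonal, and the pairing is non-degenerate on $I$. Finally $\beta|_T\in I$, and for every $\alpha\in H^*(S)$,
\[
\int_T\beta\,\alpha\ =\ \int_S\beta\,\alpha\,\zeta^c\ =\ 0.\qedhere
\]
\end{proof}

We apply the Lemma to the family of secant lines of $X$. Let $B$ be the blowing-up of $X\times X$ along the diagonal, with exceptional divisor $E$ and projections $p_1,p_2:B\lra X$. Put $V=H^0(\PP^r,\OO(1))$, and denote by $\mathcal E$ the image of the evaluation map
\[
V\otimes\OO_B\lra p_1^*\OO_X(1)\oplus p_2^*\OO_X(1).
\]
Since $V$ embeds $X$, the $2\times2$ minors of this map generate the ideal $\OO_B(-E)$. Hence $\mathcal E$ is locally free of rank two, and it sits in an exact sequence
\begin{equation}\label{E.Sequence}
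0\lra p_2^*\OO_X(1)\otimes\OO_B(-E)\lra\mathcal E\lra p_1^*\OO_X(1)\lra0.
\end{equation}
Let $S=\PP(\mathcal E)$ be the bundle of its one-dimensional quotients. The surjection $V\otimes\OO_B\lra\mathcal E$ defines a morphism $\sigma:S\lra\PP^r$, which maps the fibre over a pair of distinct points onto the line joining them.

We keep the names $p_1,p_2$ for the two maps $S\lra X$. Write $h_i=p_i^*h$, let $\eta\in H^2(S)$ be the pull-back of $[E]$, and let $\zeta$ be as in the Lemma. By \eqref{E.Sequence}, the Grothendieck relation on $S$ reads
\begin{equation}\label{Relation}
(\zeta-h_1)(\zeta-h_2+\eta)\ =\ 0.
\end{equation}

\begin{lemma}\label{Chern.Lemma}
Let $\gamma\in H^n_\prim(X)$, and put $\beta=p_1^*\gamma-p_2^*\gamma\in H^n(S)$. Then $\beta\,\zeta^{n+2}=0$.
\end{lemma}

\begin{proof}
The maps $p_1$ and $p_2$ agree over $E$, so $\beta$ restricts to zero there. Hence $\beta\eta=0$. Since $\gamma h=0$, we also have $\beta h_1h_2=0$. Multiplying \eqref{Relation} by $\beta$ therefore gives $\beta\zeta^2=\beta\zeta(h_1+h_2)$, and by induction
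\[
\beta\,\zeta^{n+2}\ =\ \beta\,\zeta\,(h_1+h_2)^{n+1}.
\]
Using $\gamma h=0$ once more,
\[
\beta\,(h_1+h_2)^{n+1}\ =\ p_1^*\gamma\cdot h_2^{n+1}\,-\,p_2^*\gamma\cdot h_1^{n+1}.
\]
This vanishes because $h^{n+1}=0$ on $X$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Descent.Prop}]
The center of $\pi$ is a general linear space $\Lambda$ of codimension $n+2$, and it is disjoint from $X$. By Bertini, $T=\sigma^{-1}(\Lambda)$ is smooth. Two distinct points of $X$ have the same image under $\pi$ exactly when the line joining them meets $\Lambda$. Thus $(p_1,p_2)$ on $T$, together with the diagonal map on $X$, gives a surjection
\[
X'\ =\ T\sqcup X\lra X\times_ZX.
\]
If $\gamma$ is primitive, then $p_1^*\gamma-p_2^*\gamma$ vanishes on $T$ by Lemmas \ref{Restriction.Lemma} and \ref{Chern.Lemma}, and it vanishes trivially on the diagonal copy of $X$. So $\gamma\in\pi^*H^n(Z)$ by (D3).
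\end{proof}

\begin{remark}[The image of $\pi^*$]\label{Image.Remark}
Define
\[
P\ =\ \begin{cases}H^n_\prim(X)&\text{if $n$ is odd,}\\ H^n_\prim(X)\oplus\QQ\cdot h^{n/2}&\text{if $n$ is even.}\end{cases}
\]
As $h$ is pulled back from $Z$, the Proposition gives $P\subseteq\pi^*H^n(Z)$. In fact equality holds. If $\gamma$ comes from $Z$, then $\beta=p_1^*\gamma-p_2^*\gamma$ vanishes on $T$, so $\beta\zeta^{n+2}=0$. Pushing this forward to $X\times X$, and using $\beta\eta=0$, we find
\[
(\gamma\otimes1-1\otimes\gamma)\cdot\sum_{a+b=n+1}h^a\otimes h^b\ =\ 0.
\]
The K\"unneth component in $H^{n+2}(X)\otimes H^{2n}(X)$ shows that $\gamma h=0$ when $n$ is odd, and that $\gamma h$ is a multiple of $h^{n/2+1}$ when $n$ is even. So the rest of $H^n(X)$ does not descend to $Z$. This is why Theorem \ref{Main.Thm} needs the correction term in Theorem \ref{Prim.Thm}.
\end{remark}

\section{Degenerations of hypersurfaces: preliminaries}

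Here we prepare the second step of the argument. The first subsection follows cohomology classes from a special fibre to nearby ones. The second measures the effect of one isolated singular point, and the third deforms a general projection to a hypersurface having just such a point.

\subsection{Specialization}

Consider a family of hypersurfaces
\[
Z_t\ =\ \{F+tG=0\}\ \subseteq\ \PP^{n+1}
\]
of degree $d$ over a small disc, with total space $\mathcal Z$. All the fibres are allowed to be singular. For small $t\ne0$ there is a specialization map
\[
\mathrm{sp}:H^n(Z_0)\cong H^n(\mathcal Z)\lra H^n(Z_t).
\]
The vector space $H^n(Z_t)$ carries a limit mixed Hodge structure $\Hlim$, with two properties:
\begin{enumerate}
\item[(L1)] The map $\mathrm{sp}:H^n(Z_0)\lra\Hlim$ is a morphism of mixed Hodge structures.
\item[(L2)] One has $\dim\Gr_F^p\Hlim=\dim\Gr_F^pH^n(Z_t)$ for all $p$ and all small $t\neq0$, where $H^n(Z_t)$ is given Deligne's mixed Hodge structure.
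\end{enumerate}
When the general fibre is smooth, this is due to Schmid \cite{Schmid} and Steenbrink \cite{Steenbrink1}. In general it is part of Saito's theory \cite{Saito}: the groups $H^n(Z_t)$ form an admissible variation of mixed Hodge structure over the punctured disc, and $\Hlim$ is its space of nearby cycles.

\begin{proposition}\label{Specialization.Prop}
Assume that $Z_0$ is reduced and irreducible, and let $\pi:X\lra Z_0$ be a birational morphism from a smooth projective variety. Let $P\subseteq H^n(X)$ be a sub-Hodge structure, contained in $\pi^*H^n(Z_0)$, on which the intersection form is non-degenerate. Then for small $t\ne0$,
\[
\dim P^{p,n-p}\ \le\ \dim\Gr_F^pH^n(Z_t).
\]
\end{proposition}

\begin{proof}
Let $Q=(\pi^*)^{-1}(P)$, a sub-mixed Hodge structure of $H^n(Z_0)$ that maps onto $P$. The fundamental cycles of $Z_t$ and $Z_0$ are homologous in $\mathcal Z$, and $\pi_*[X]=[Z_0]$. So for $a,b\in Q$,
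\[
\int_{Z_t}\mathrm{sp}(a)\cdot\mathrm{sp}(b)\ =\ \int_{Z_0}a\cdot b\ =\ \int_X\pi^*a\cdot\pi^*b.
\]
If $\mathrm{sp}(a)=0$, then $\pi^*a\in P$ is orthogonal to $P$, and hence zero. Thus $Q\lra P$ factors through $\mathrm{sp}(Q)$. By (L1), this exhibits $P$ as a quotient of a sub-mixed Hodge structure of $\Hlim$. The functor $\Gr_F^p$ is exact on mixed Hodge structures, so the inequality follows from (L2).
\end{proof}

\subsection{Hypersurfaces with one singular point}

Assume that $n\ge2$ and $d\ge3$. Give weights $\frac12,\frac12,\frac1d,\ldots,\frac1d$ to local analytic coordinates $u,v,w_1,\ldots,w_{n-1}$. We say that a hypersurface singularity has \emph{type $(2,2,d,\ldots,d)$} if in some such coordinates it is defined by
\begin{equation}\label{Type.Eqn}
f\ =\ uv+g(w_1,\ldots,w_{n-1})+(\text{terms of weight}>1),
\end{equation}
where $g$ is a form of degree $d$ with an isolated critical point. After rescaling $u$ and $g$, any unit multiple of $f$ has the same shape.

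Let $\Phi$ be the Milnor fibre of $f$. Steenbrink \cite{Steenbrink2} puts a mixed Hodge structure on $H^n(\Phi)$. We write $H^n(\Phi)_{\ne1}$ for the sum of the generalized eigenspaces of the monodromy with eigenvalue different from $1$. Normalize the spectrum of $f$ to lie in $(0,n+1)$. Then for $p+q=n$, the dimension of $\Gr_F^pH^n(\Phi)_{\neq 1}$ is the number of spectral numbers in the open interval $(q,q+1)$.

\begin{lemma}\label{Spectrum.Lemma}
For $f$ as in \eqref{Type.Eqn} and $p+q=n$,
\[
\dim\Gr_F^pH^n(\Phi)_{\ne1}\ =\ M(p-1,q-1).
\]
\end{lemma}

\begin{proof}
The germ $f$ is semi-quasihomogeneous. It is therefore joined to $uv+w_1^d+\ldots+w_{n-1}^d$ through germs with the same Milnor number \cite[\S12]{AGV}, and the spectrum is constant in such a family \cite{Varchenko1}. By the formula for quasihomogeneous germs \cite{Steenbrink3}, the spectrum consists of the numbers
\[
1+\frac{a_1+\ldots+a_{n-1}}{d},\qquad 0<a_i<d.
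\]
Such a number lies in $(q,q+1)$ if and only if $a_n=qd-(a_1+\ldots+a_{n-1})$ satisfies $0<a_n<d$. So we are counting the $n$-tuples with $0<a_i<d$ and sum $qd$. There are $M(p-1,q-1)$ of these, including when $p=0$ or $q=0$, where there are none.
\end{proof}

\begin{proposition}\label{One.Point.Prop}
Let $Z'\subseteq\PP^{n+1}$ be a hypersurface of degree $d$ whose only singular point $z$ has type $(2,2,d,\ldots,d)$. Then for $p+q=n$,
\[
\dim\Gr_F^pH^n(Z')\ \le\ M(p,q)+\delta_{pq}-M(p-1,q-1).
\]
\end{proposition}

\begin{proof}
Let $F'$ be the equation of $Z'$, and consider the smoothing $\{F'+sG'=0\}$, where $G'$ is a general form of degree $d$. Since $G'(z)\ne0$, the total space is smooth along $Z'$. The only critical point of $s$ on $Z'$ is $z$, where $s=-F'/G'$ has the shape \eqref{Type.Eqn}. By \cite[\S3]{Steenbrink2} there is an exact sequence of mixed Hodge structures
\[
0\lra H^n(Z')\lra\Hlim\lra H^n(\Phi)\lra H^{n+1}(Z').
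\]
It is compatible with the semisimple part of the monodromy, which acts trivially on $H^*(Z')$. Hence $H^n(Z')$ lies in the summand of $\Hlim$ with eigenvalue $1$, and the complementary summand is isomorphic to $H^n(\Phi)_{\ne1}$. It follows that
\[
\dim\Gr_F^pH^n(Z')+\dim\Gr_F^pH^n(\Phi)_{\ne1}\ \le\ \dim\Gr_F^p\Hlim.
\]
The right-hand side equals $M(p,q)+\delta_{pq}$ by (L2) and \eqref{Griffiths.Eqn}. Now apply Lemma \ref{Spectrum.Lemma}.
\end{proof}

\subsection{A partial smoothing of a general projection}

Let $X\subseteq\PP^r$ be smooth, irreducible and non-degenerate, of dimension $n\ge2$, codimension $e\ge2$ and degree $d$. Note that $d\ge e+1\ge3$. Let $\pi:X\lra Z\subseteq\PP^{n+1}$ be a general projection. The next statement is classical.

\begin{lemma}\label{Double.Point.Lemma}
The map $\pi$ is birational, and $Z$ has degree $d$. Moreover there is a point $z\in Z$ near which $Z$ is the union of two smooth analytic branches with distinct tangent hyperplanes.
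\end{lemma}

\begin{proof}
Let $\Pi\subseteq\PP^{n+1}$ be a general plane. Then $C=\pi^{-1}(\Pi)$ is a general curve section of $X$, smooth and non-degenerate in $\PP^{e+1}$, and $C\lra\Pi$ is a general projection of this curve. So $C$ maps birationally onto a plane curve of degree $d$ with at worst nodes \cite[IV.3]{Hartshorne}. This gives the first sentence.

Since $e\ge2$, Castelnuovo's bound shows that $g(C)<\binom{d-1}{2}$. So the plane curve has a node $z$. The scheme-theoretic fibres of $X\lra Z$ and of $C\lra\Pi$ over $z$ coincide, and therefore consist of two reduced points. Thus $\pi$ is an immersion at both points, and $Z$ has exactly two smooth branches at $z$. As $C$ is smooth, each branch is transverse to $\Pi$. Their tangent hyperplanes meet $\Pi$ in the two tangent lines at the node, so they are distinct.
\end{proof}

\begin{proposition}\label{Smoothing.Prop}
Let $F$ be the equation of $Z$. There is a form $G$ of degree $d$ such that for all small $t\ne0$, the hypersurface $Z_t=\{F+tG=0\}$ has exactly one singular point, and this point has type $(2,2,d,\ldots,d)$.
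\end{proposition}

\begin{proof}
Take $z$ as in Lemma \ref{Double.Point.Lemma}, and let $W$ be the vector space of forms of degree $d$ vanishing to order $d$ at $z$. In affine coordinates centered at $z$, these are all the homogeneous polynomials of degree $d$. The linear system spanned by $F$ and $W$ has $z$ as its only base point. By Bertini there is a dense open set $W^0\subseteq W$ such that $\{F+G=0\}$ is smooth away from $z$ for $G\in W^0$. Fix a general $G\in W^0$. Then $tG\in W^0$ for all but finitely many $t$.

Near $z$ we can write $F=uv$, where $u,v$ are part of a system of analytic coordinates $u,v,w_1,\ldots,w_{n-1}$. The expansion of $G$ in these coordinates contains only monomials of degree $\ge d$. As $d\ge3$, all such monomials have weight $>1$, except for those of degree exactly $d$ in the $w_i$ alone. Hence
\[
F+tG\ =\ uv+t\,g(w_1,\ldots,w_{n-1})+(\text{terms of weight}>1),
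\]
where $g$ is the restriction of $G$ to the subspace $\{du=dv=0\}$ of the tangent space at $z$. Since $G$ is general, $g$ has an isolated critical point.
\end{proof}

\section{Proofs of Theorems \ref{Main.Thm} and \ref{Prim.Thm}}

We treat primitive cohomology first, and then sum over the Lefschetz decomposition. Replacing $\PP^r$ by the span of $X$, we assume that $X$ is non-degenerate, of codimension $e$.

\begin{proof}[Proof of Theorem \ref{Prim.Thm}]
Let $\pi:X\lra Z$ be a general projection, and let $P\subseteq H^n(X)$ be the sub-Hodge structure defined in Remark \ref{Image.Remark}. Thus
\[
\dim P^{p,q}\ =\ h^{p,q}_\prim(X)+\delta_{pq}.
\]
The intersection form is non-degenerate on $H^n_\prim(X)$ by the hard Lefschetz theorem. When $n$ is even, the class $h^{n/2}$ is orthogonal to $H^n_\prim(X)$ and has self-intersection $d$. So the form is non-degenerate on $P$. Moreover $P\subseteq\pi^*H^n(Z)$ by Proposition \ref{Descent.Prop}.

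Now take the family $Z_t$ of Proposition \ref{Smoothing.Prop}, with $Z_0=Z$. For small $t\neq0$, Propositions \ref{Specialization.Prop} and \ref{One.Point.Prop} give
\[
h^{p,q}_\prim(X)+\delta_{pq}\ \le\ \dim\Gr_F^pH^n(Z_t)\ \le\ M(p,q)+\delta_{pq}-M(p-1,q-1).\qedhere
\]
\end{proof}

For $1\le i\le n$, denote by $X_i$ a general linear section of $X$ of dimension $i$. It is smooth, irreducible and non-degenerate in $\PP^{i+e}$, of degree $d$.

\begin{lemma}\label{Section.Lemma}
Restriction embeds $H^i_\prim(X)$ as a sub-Hodge structure of $H^i_\prim(X_i)$.
\end{lemma}

\begin{proof}
By the Lefschetz hyperplane theorem, restriction to $X_i$ is injective on $H^i$ and bijective on $H^{i-2}$. Dually, the Gysin map $H^{i+2}(X_i)\lra H^{2n-i+2}(X)$ is bijective. For $\gamma\in H^i_\prim(X)$, it sends $(\gamma h)|_{X_i}$ to $\gamma h^{n-i+1}=0$. Hence $\gamma|_{X_i}$ is primitive.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main.Thm}]
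If $e\le1$, the statement follows from \eqref{Griffiths.Eqn} and the Lefschetz hyperplane theorem. So assume that $e\ge2$. Both sides of the inequality are symmetric in $p$ and $q$, as one sees for $M$ by replacing $a_i$ with $d-a_i$. We may therefore suppose that $k=p-q\ge0$. The Lefschetz decomposition gives
\[
h^{p,q}(X)\ =\ h^{k,0}(X)+\sum_{j=1}^{q}h^{k+j,\,j}_\prim(X).
\]
For $1\le j\le q$ we have $2\le k+2j\le n$. By Lemma \ref{Section.Lemma}, and Theorem \ref{Prim.Thm} applied to $X_{k+2j}$,
\[
h^{k+j,\,j}_\prim(X)\ \le\ M(k+j,j)-M(k+j-1,j-1).
\]
Adding these inequalities, we arrive at
\begin{equation}\label{Telescoped.Eqn}
h^{p,q}(X)\ \le\ M(p,q)-\binom{d-1}{k+1}+h^{k,0}(X).
\end{equation}

If $k=0$, the right-hand side is $M(p,p)+2-d$, which is less than $M(p,p)+1$. If $k\ge1$, then Harris's bound \eqref{Harris.Eqn} for $X_k$ yields
\[
h^{k,0}(X)\ \le\ h^{k,0}(X_k)\ \le\ \sum_{i=1}^e\binom{m_i}{k+1}\ \le\ \binom{d-1}{k+1}.
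\]
For the last inequality, divide a set of $d-1$ elements into blocks of sizes $m_1,\ldots,m_e$. The sum counts those $(k+1)$-element subsets that lie in a single block. If $d\ge k+2$, then some $(k+1)$-element subset meets two blocks, so the inequality is strict. Together with \eqref{Telescoped.Eqn}, this proves both assertions.
\end{proof}

\end{document}
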